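\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\fp{{\mathfrak p}}
\def\be{{\mathbf e}}
\def\eps{\varepsilon}
\def\supp{\operatorname{supp}}
\def\dir{\operatorname{dir}}
\def\sd{\operatorname{sd}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Homotopical systolic freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed simply connected manifold of dimension at least $3$ carries metrics of bounded geometry and arbitrarily large volume $V$ in which any union of $V^{1-\eps}$ unit balls can be contracted to a point. The exponent $1$ cannot be exceeded. For an arbitrary fundamental group, the contraction takes place in the universal cover.

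We also show that every compact $n$-manifold has metrics of arbitrarily small volume in which, for all $2\le m<n$ at once, each $m$-dimensional polyhedron of less than unit volume can be deformed into the $(m-1)$-skeleton.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

How large must a subset of a Riemannian manifold be in order to carry some of its topology? M.~Katz and A.~Suciu \cite{KS} proved that, for $2\le m<n$, every compact $n$-manifold has metrics of arbitrarily small volume in which the orientable $m$-submanifolds of volume less than one vanish in rational homology. They asked whether this persists modulo $2$ \cite[Question 7.1]{KS}.

Homology detects only part of what a subset can carry. The graph of the Hopf map is a $3$-sphere in $S^2\times S^4$ on which all cohomology classes of positive degree vanish, and yet it cannot be contracted. We prove that freedom holds for homotopy as well, at almost the largest conceivable rate. A metric has {\em bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. Skeleta $X^{(j)}$ refer to any triangulation.

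\begin{theorem}
\label{thm:main}
Let $X$ be a closed connected smooth manifold of dimension $n\ge3$, and let $\eps>0$. There is a constant $C$ such that, for every $s\ge1$, the manifold $X$ has a metric of bounded geometry and volume at most $Cs^{1+\eps}$ in which every union $Z$ of at most $s$ unit balls has the following properties.
\begin{enumerate}
\item[(a)] The preimage of $Z$ in the universal cover $\widetilde X$ is contractible in $\widetilde X$.
\item[(b)] $Z$ can be deformed into $X^{(2)}$, and into $X^{(1)}$ if $\pi_1(X)$ is free.
\item[(c)] The restriction $H^m(X;A)\to H^m(Z;A)$ is zero for every $m\ge2$ and every local system $A$.
\end{enumerate}
\end{theorem}

In particular, $Z$ contains no essential sphere of any dimension $\ge2$. If $X$ is simply connected, then every bundle over $X$, and every reduced class in any generalised cohomology theory, is trivial on $Z$.

The second theorem is the homotopical form of \cite[Theorem 1.1]{KS}, in the full range of dimensions and for every fundamental group. An {\em $m$-polyhedron in $X$} is a Lipschitz map to $X$ from a compact polyhedron of dimension $m$. Its {\em volume} is the Hausdorff $m$-measure of its image, so multiplicities are not counted.

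\begin{theorem}
\label{thm:abs}
Every compact smooth manifold $X$ of dimension $n\ge3$ admits metrics of arbitrarily small volume such that, for all $2\le m<n$, every $m$-polyhedron in $X$ of volume less than one is homotopic to a map into $X^{(m-1)}$.
\end{theorem}

Thus volume does not constrain the higher {\em absolute systoles} of M.~Gromov (see \cite{G}, \cite{BW}). The theorem of Katz and Suciu follows, with any coefficients, and so does a positive answer to their question.

Our proof starts from the principle behind the pullback arguments of I.~Babenko \cite{B} and of \cite{KS}: cells of lower dimension are free of charge. We map a simplex to a complex in which it covers few top-dimensional simplices, and then iterate. Dimension can drop only $n$ times, so the uncontrolled part of the map does not affect the exponent. A second iteration surrounds each small set by a slightly larger one, whose cohomology in degrees $\ge2$ dies on the first. This disposes of the higher obstructions one at a time.

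The map of the simplex comes from polynomial interpolation. Hiding a value among the values of a polynomial is A.~Shamir's secret sharing \cite{Sh}. Its compatibility with products was exploited in \cite{BGW}, and combining coprime denominators to work over $\Z$ is an idea of R.~Cramer and S.~Fehr \cite{CF}.

\begin{remark}[Quantum codes]
Related phenomena are known for chain complexes over finite fields. Golowich and Guruswami \cite{GG} reach almost linear distance by iterating products with one fixed complex, and Li, Li and Liu \cite{LLL} combine almost linear distance with nonzero cup products, using Reed--Solomon codes. We do not use these results.
\end{remark}

Section~\ref{sec:constraint} compares Theorem~\ref{thm:main} with known bounds and recalls two tools. Section~\ref{sec:pull} sets up the pullback of subdivisions. Section~\ref{sec:proof} deduces both theorems from Proposition~\ref{prop:model}, which is proved in Sections~\ref{sec:sparse} and~\ref{sec:conclusion}. Section~\ref{sec:questions} states what remains open.

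\section{Freedom and constraint in bounded geometry}
\label{sec:constraint}

A closed $n$-manifold of bounded geometry and volume $V$ is covered by $C(n)V$ unit balls, and $H^n(X;\Z_2)\ne0$. Hence the volume in Theorem~\ref{thm:main} is at least $s/C(n)$, and the exponent is optimal up to $\eps$. Degree $1$ must be excluded from Theorem~\ref{thm:abs} because of Gromov's inequality for essential manifolds \cite{G}. Further constraints involving the $1$-systole in bounded geometry are proved in \cite{ABG}.

Freedom modulo $2$ was discovered by M.~Freedman \cite{Fr}, with a gain that is a power of $\log V$. A gain by a power of $V$ was obtained by Freedman and Hastings \cite{FH} in dimension $11$, and by Fr\k{a}czyk and Lowe \cite{FL} for congruence covers of octonionic hyperbolic manifolds. These rates concern homology, and the manifold changes along the sequence. Here it is prescribed.

Simplicial complexes are metrised by unit regular simplices. We write $|K|$ for the number of simplices of $K$. The {\em degree} $\deg K$ is the largest number of simplices sharing a vertex. The first tool is the Federer--Fleming deformation by radial projections \cite{FF}.

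\begin{lemma}
\label{lem:FF}
Let $Y$ be a finite complex of dimension at most $n+1$, let $Y_1$ be a subcomplex, and let $f$ be an $m$-polyhedron in $Y$ having volume $v$ outside $Y_1$. Then $f$ is homotopic to a map into the union of $Y_1$, of $Y^{(m-1)}$, and of at most $C(n)v$ simplices of dimension $m$. During the homotopy no point leaves a closed simplex.
\end{lemma}

\begin{lemma}[{\cite[Theorem A.2]{MW}}]
\label{lem:smooth}
Let $K$ be a smooth triangulation of a closed $n$-manifold $X$. Then $X$ has a metric of bounded geometry which is bilipschitz homeomorphic to $K$, with a constant depending only on $n$ and on a bound for $\deg K$.
\end{lemma}

\section{Pulling back subdivisions}
\label{sec:pull}

Let $\Delta$ be the simplex with vertices $0,\dots,n$. A {\em coloured complex} is a finite simplicial complex with a simplicial map to $\Delta$ that is injective on each simplex. The barycentric subdivision of a complex of dimension at most $n$ is coloured by dimension.

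A {\em complex over $\Delta$} is a complex $L=L_\Delta$ with a subcomplex $L_\tau$ for each face $\tau$, such that $L_\tau\cap L_{\tau'}=L_{\tau\cap\tau'}$ and $L_\emptyset=\emptyset$. If $K$ is coloured, we form $L(K)$ by replacing each simplex of colour $\tau$ with a copy of $L_\tau$. A map, homotopy or chain map is {\em carried} if it respects the pieces indexed by the faces. A carried map $F:\Delta\to L$ induces $F:K\to L(K)$. Local systems on $K$ pass to $L(K)$ through a carried map $L\to\Delta$, which is unique up to carried homotopy. The {\em carrier} of a simplex of a subdivision is the smallest original simplex containing it.

\begin{definition}
A {\em model} consists of a finite complex $L$ over $\Delta$, with $\dim L\le n$, and a carried map $F:\Delta\to L$, simplicial on a subdivision $\Delta'$. A simplex of $\Delta'$ is {\em full} if it has the dimension of its carrier and $F$ is injective on it. The {\em cost} of the model is the largest number of full simplices with a common carrier.

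The model has {\em strength} $d$ if, for every coloured $K$ and every subcomplex $Z\subset L(K)$, there is a subcomplex $K_Z\subset K$ with $|K_Z|\le|Z|/d$ such that
\[
F^*:H^m\bigl(L(K),Z\cup L(M);A\bigr)\to H^m(K,M;A)
\]
is onto for all $m\ge2$, all local systems $A$, and all subcomplexes $M\supset K_Z$.
\end{definition}

\begin{prop}
\label{prop:model}
For every $\eps>0$ there are models of arbitrarily large strength $d$ and of cost at most $d^{1+\eps}$.
\end{prop}

Nothing is claimed about the number of simplices that are not full. The next lemma, which assumes the proposition, shows that this number does not matter.

\begin{lemma}[Pullback Lemma]
\label{lem:pull}
For every $\eps>0$ there is $C=C(n,\eps)$ with the following property. For each $D\ge1$, every coloured complex $K$ has a coloured subdivision $K^D$, compatible with passage to subcomplexes, such that:
\begin{enumerate}
\item[(a)] each simplex of $K$ is cut into at most $CD^{1+\eps}$ simplices, and $\deg K^D\le C\deg K$;
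\item[(b)] for every subcomplex $Z\subset K^D$ there is a subcomplex $K_Z\subset K$, with $|K_Z|\le|Z|/D$, such that
\[
H^m(K,Z\cup M;A)\to H^m(K,M;A)
\]
is onto for all $m\ge2$, all $A$, and all subcomplexes $M\supset K_Z$ of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first normalise the model. Subdividing $\Delta'$ and $L$ barycentrically changes cost and strength by factors depending only on $n$, and makes every $L(K)$ a coloured complex. Next, precompose $F$ with the simplicial maps $\mathrm{Sd}^2\Delta'\to\mathrm{Sd}\,\Delta'\to\Delta'$. The first sends a flag to its smallest member, and the second sends a simplex to its last vertex in a fixed order. Each simplex of $\Delta'$ contains exactly one small simplex of its own dimension that is mapped onto it, and this one lies in its interior. So we may assume that {\em each closed full simplex lies in the interior of its carrier}. Fix such a model, of strength $d>1$ and cost $a\le d^{1+\eps/2}$, and put $B=|\Delta'|$.

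Let $K_0=K$ and $K_{i+1}=L(K_i)$. Then $F:K_i\to K_{i+1}$ is simplicial on a subdivision $K_i'$. Let $r$ be least with $d^r\ge2^{n+1}D$. Pulling back $K'_0,\dots,K'_{r-1}$ divides $K$ into convex cells
\[
\{x: F^i(x)\in\sigma_i\text{ for }0\le i<r\}.
\]
They are indexed by the sequences $\sigma=(\sigma_i)$, $\sigma_i\in K'_i$, in which $F(\sigma_i)$ is the carrier of $\sigma_{i+1}$. Call $i$ a {\em drop} of $\sigma$ if $\sigma_i$ is not full. The dimension of the carrier never increases, and it decreases at each drop, so there are at most $n$ drops. Hence at most $(r+1)^nB^na^r\le CD^{1+\eps}$ cells have a given carrier in $K$.

Let $\rho$ be a face of $\sigma$, so that $\rho_i\subset\sigma_i$ for all $i$. If $\sigma_i$ is full, then $\rho_i$ has the same carrier. If both are full, they are therefore equal. Thus $\rho$ and $\sigma$ disagree in at most $2n$ places. Consider a maximal run of consecutive disagreements. If it starts at $i>0$, then $\rho_i\subsetneq\sigma_i$ have the same carrier, so $i$ is a drop of $\rho$. If it ends at $i<r-1$, then $F(\rho_i)=F(\sigma_i)$, so $i$ is a drop of $\sigma$. Either cell therefore confines the disagreements to a set of at most $2n(n+1)$ places. At each place the other cell has at most $B$ options, except that $\sigma_0$ has at most $B\deg K$.

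It follows that each cell has at most $C$ faces and is a face of at most $C\deg K$ cells, with $C$ independent of $r$. The barycentric subdivision $K^D$ of this cell complex satisfies (a).

For (b), the set $F^r(Z)$ lies in a subcomplex $Z_r\subset K_r$ with $|Z_r|\le2^{n+1}|Z|$. Define $Z_i=(K_i)_{Z_{i+1}}$ by descending induction, and let $K_Z=Z_0$. Given $M_0=M\supset Z_0$, put $M_{i+1}=Z_{i+1}\cup L(M_i)$. Every class in $H^m(K,M;A)$ is then pulled back from $H^m(K_r,M_r;A)$, and $F^r$ maps $Z\cup M$ into $M_r$.
\end{proof}

\section{Proof of homotopical freedom}
\label{sec:proof}

Higher obstructions are defined only where the lower ones vanish, so they need not extend to $X$. The following lemma deals with such classes. Fix a coloured smooth triangulation $X_0$ of $X$ and an integer $k>2n$. Put $X_{i+1}=X_i^D$, using Lemma~\ref{lem:pull} with $\eps=1/k$. Then $|X_k|\le CD^{k+1}$ and $\deg X_k\le C$. Constants in this section are independent of $D$.

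\begin{lemma}
\label{lem:enlarge}
Every subcomplex $Z\subset X_k$ with $|Z|<D^k$ lies in a subcomplex $Z'$ such that $|Z'|\le CD^2|Z|$, and $H^m(Z';A)\to H^m(Z;A)$ is zero for all $m\ge2$ and all local systems $A$ on $Z'$.
\end{lemma}

\begin{proof}
Put $M_k=Z$. Given $M_{i+1}\subset X_{i+1}$, let $S_i$ be the smallest subcomplex of $X_i$ containing it. Let $M_i\subset S_i$ be given by Lemma~\ref{lem:pull}(b), applied to $M_{i+1}\subset S_i^D$. Then $|M_i|\le D^{i-k}|Z|$, so $M_0$ is empty. Set $Z'=\bigcup S_i$. Since $|S_i|\le2^{n+1}|M_{i+1}|$, the number of simplices of $X_k$ in $S_i$ is at most
\[
2^{n+1}D^{i+1-k}|Z|\,(CD^{1+1/k})^{k-i}\le C'D^2|Z|.
\]
Suppose that $u\in H^m(Z';A)$ vanishes on $M_i$. Then $u|_{S_i}$ comes from $H^m(S_i,M_i;A)$, hence from $H^m(S_i,M_{i+1}\cup M_i;A)$. So $u$ vanishes on $M_{i+1}$, and by induction on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
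Choose $k$ with $(k+1)/(k-2n)\le1+\eps$. Put $D^{k-2n}=C_1s$, with $C_1$ a large constant, and apply Lemma~\ref{lem:smooth} to $X_k$. The volume is at most $Cs^{1+\eps}$. A union of $s$ unit balls lies in a subcomplex $Z_n$ with $|Z_n|\le Cs$. If $C_1$ is large, Lemma~\ref{lem:enlarge} applies $n-1$ times and gives
\[
Z_n\subset Z_{n-1}\subset\dots\subset Z_1,
\]
where each inclusion is zero on cohomology in degrees $\ge2$, with all local coefficients. This proves (c).

The cohomology of a covering space is cohomology of the base with coinduced coefficients. Hence the inclusions of the preimages $\widetilde Z_{j+1}\subset\widetilde Z_j$ are also zero in degrees $\ge2$. We claim that $\widetilde Z_j\to\widetilde X$ is null-homotopic on the $j$-skeleton. This is clear for $j=1$. Given the claim for $j$, a choice of null-homotopy defines an obstruction class in $H^{j+1}(\widetilde Z_j;\pi_{j+1}\widetilde X)$. It vanishes on $\widetilde Z_{j+1}$, which gives the claim for $j+1$. The case $j=n$ is (a).

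In the same way, $Z_j\to X$ is homotopic to a map sending the $j$-skeleton into $X^{(2)}$. The induction starts at $j=2$, and the obstructions lie in $H^{j+1}(Z_j;\pi_{j+1}(X,X^{(2)}))$. If $\pi_1(X)$ is free, replace $X^{(2)}$ by a wedge of circles mapping isomorphically on $\pi_1$. The relative groups are then the abelian groups $\pi_{j+1}(X)$, and the induction starts at $j=1$. This proves (b).
\end{proof}

\begin{cor}
\label{cor:vol}
The metrics of Theorem~\ref{thm:main} can be chosen so that every $m$-polyhedron $f$ of volume at most $s$, with $m\ge2$, induces zero on $H^m(X;A)$ for all $A$. If $m\ge3$, then $f$ is homotopic to a map into $X^{(m-1)}$.
\end{cor}

\begin{proof}
Lemma~\ref{lem:FF} moves $f$ into the union of $X_k^{(m-1)}$ and at most $Cs$ simplices. Classes of degree $m$ vanish there, once $C_1$ is large. For $m\ge3$, the only obstruction to the deformation is pulled back from $H^m(X;\pi_m(X,X^{(m-1)}))$.
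\end{proof}

For $m=2$ the last obstruction is nonabelian. We make it abelian by first moving away from the dual skeleton of codimension $3$. The argument is the same for every $m$.

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
A manifold with boundary is a retract of its double, so let $X$ be closed. For a large integer $\lambda$, let $K$ be the barycentric subdivision of the $\lambda$-fold edgewise subdivision of $X_0$. It has bounded degree and at most $C\lambda^n$ simplices. On each of them, the barycentric coordinates $x_v$ of $X_0$ vary by at most $1/\lambda$.

Choose independent uniform numbers $t_v\in[0,\frac1{2n+2}]$, and send each vertex of $K$ to the vertex $v$ of $X_0$ that maximises $x_v+t_v$ there. This $v$ has $x_v>0$, so we obtain a simplicial map $g:K\to X_0$ homotopic to the identity. If a simplex has an image of dimension at least $j$, then $j+1$ of the numbers $x_v+t_v$, with $v$ in its carrier, agree to within $C/\lambda$ at its barycentre. This has probability at most $C\lambda^{-j}$.

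Form $K^\lambda$ by Lemma~\ref{lem:pull}. Let $Z\subset K^\lambda$ be a union of at most $c\lambda^{m+1}$ closed $m$-simplices, and let $S$ be the smallest subcomplex of $K$ containing it. Then $|S|\le Cc\lambda^{m+1}$ and $|S_Z|\le Cc\lambda^m$. For small $c$ we can therefore choose $g$ with
\[
g(S)\subset X_0^{(m)},\qquad g(S_Z)\subset X_0^{(m-1)}.
\]
Put $M=S\cap g^{-1}(X_0^{(m-1)})$. Each $m$-simplex $\tau$ of $X_0$ defines a class in $H^m(X_0^{(m)},X_0^{(m-1)};\Z)$. By Lemma~\ref{lem:pull}(b), its pullback to $(S,M)$ vanishes on $(Z,Z\cap M)$. By Hopf's extension theorem, the map $g:Z\cap g^{-1}(\partial\tau)\to\partial\tau$ extends to a map $Z\cap g^{-1}(\tau)\to\partial\tau$. Linear homotopies in the simplices $\tau$ now deform $g|_Z$ into $X_0^{(m-1)}$. By cellular approximation, the same holds for $Z\cup(K^\lambda)^{(m-1)}$.

Lemmas~\ref{lem:FF} and~\ref{lem:smooth} thus give a metric of volume at most $C\lambda^{n+1+\eps}$ in which $m$-polyhedra of volume less than $c'\lambda^{m+1}$ deform into $X^{(m-1)}$. Multiply lengths by $C_2\lambda^{-n/(n-1)}$. The threshold becomes $c'C_2^m\lambda^{1-m/(n-1)}$, which is at least $1$ for all $m<n$ if $C_2$ is large. The volume becomes $O(\lambda^{\eps-1/(n-1)})$. Take $\eps<1/(n-1)$.
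\end{proof}

\section{Sparse chains by interpolation}
\label{sec:sparse}

We now construct the algebraic part of a model. For an abelian group $G$, let $I(G)$ be the augmentation ideal of $\Z[G]$, with basis $\br g=[g]-[0]$, $g\ne0$. Write $\|\cdot\|$ for the $\ell^1$-norm in this basis, and put $J(G)=I(G)^{n+1}$.

Suppose $G$ is free of finite rank. Then $I/J$ is free, and rationally it is dual to the polynomials of degree at most $n$ without constant term. So, for any subring $\cO\subset\overline\Q$, we have the {\em moment criterion}: $\sum a_i\br{g_i}$ lies in $J(G)\otimes\cO$ if and only if $\sum a_iP(g_i)=0$ for every product $P$ of between $1$ and $n$ homomorphisms $G\to\overline\Q$.

For a simplicial abelian group $E$, we form $I(E)$ and $J(E)$ levelwise and regard them as chain complexes. If $E_0=0$ and each $E_j$ is free of finite rank, then
\begin{equation}
\label{eq:Q}
H_j(J(E))=0\quad\text{for }j\le n.
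\end{equation}
This is a case of D.~Quillen's theorem that the $(n+1)$-st power of a connected, levelwise regular ideal in a simplicial commutative ring is $n$-connected \cite[Theorem 6.12]{Q}, \cite[Theorem 7.10.38]{GR}.

For a simplicial set $W$, let $\Gamma W=\Z[W]/\Z[\mathrm{sk}_1W]$. Coloured complexes are ordered by colour, and so are simplicial sets. Given nonempty finite sets $\cF_\tau$ indexed by the faces of $\Delta$, put
\[
\cF(K)=\prod_{\sigma\in K}\cF_{\mathrm{colour}(\sigma)},\qquad
E(\sigma)=\operatorname{Maps}(\cF(\sigma),\Gamma\sigma),
\]
where a simplex is regarded as the complex of its faces. Then $E(\tau)\cap E(\tau')=E(\tau\cap\tau')$ inside $E(\Delta)$. The constant functions give a simplicial map $w:\tau\to E(\tau)$.

\begin{prop}
\label{prop:alg}
For every $\eps>0$ there are arbitrarily large $d$, sets $\cF_\tau$, a simplicial subset $E^\flat\subset E(\Delta)$ containing $0$, and a carried chain map $\phi:C_*(\Delta)\to I(E(\Delta))$ supported in $E^\flat$, such that:
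\begin{enumerate}
\item[(a)] $\phi(\tau)-\br{w\tau}\in J(E(\tau))$ for every face $\tau$;
\item[(b)] $\|\phi(\tau)\|\le d^{1+\eps}$;
\item[(c)] given a coloured $K$ and elements $y_i\in E^\flat\cap E(\sigma_i)$, where $\sigma_i\in K$ and $1\le i\le t$, there are $f\in\cF(K)$ and a subcomplex $M\subset K$ with $|M|\le t/d$ such that every $y_i(f)$ lies in $\Gamma M$.
\end{enumerate}
\end{prop}

The proof occupies this section. For integers $k$ and $q$, put
\begin{gather*}
\ell=(n+1)n^{2n+1}k,\qquad B=(3\ell)^n,\\
N=B^{n+1}(2q+1)^{n+1}\ell^q,\qquad d_0=\frac{k^q}{B\ell^n}.
\end{gather*}
Taking first $k$ and then $q$ large, we arrange that $d_0>1$ and $N\le d_0^{1+\eps/2}$. We will have $d=d_0^r$ with $r$ large. Constants below may depend on every choice except $r$.

\subsection{Interpolation at one prime}
\label{ss:prime}
Fix a maximal ideal of the ring of all algebraic integers, of residue characteristic $p$. The roots of unity of order prime to $p$ reduce bijectively onto $\overline{\mathbb F}_p^{\,\times}$. Choose $\ell$ distinct ones, $\beta_1,\dots,\beta_\ell$. Choose further ones $\eta_1,\dots,\eta_q$, so that the residue of each has degree at least $k$ over the field generated by all the earlier residues. Let $R$ be the cyclotomic ring generated by all these roots, $\fp$ its chosen prime, and $\cO=R_\fp$. Put $Q=p^n$ if $p\le n$, and $Q=1$ otherwise. Define
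\[
\Sigma=\{\beta_1^Q,\dots,\beta_\ell^Q\},\qquad \omega=(\eta_1^Q,\dots,\eta_q^Q).
\]
Lagrange interpolation gives $c_a(z)\in\cO$, for $z\in\Sigma$ and $1\le a\le q$, with
\begin{equation}
\label{eq:lagrange}
\sum_i c_a(\beta_i^Q)P(\beta_i)=P(\eta_a)\quad\text{whenever }\deg P<\ell.
\end{equation}

Let $T\subset\Sigma^q$ have fewer than $k^q$ points. Some nonzero polynomial over $\Q(\beta_1,\dots,\beta_\ell)$, of degree less than $k$ in each of $q$ variables, vanishes on $T$. Divide it by a coefficient of least valuation. By the choice of the $\eta_a$, its value at $\omega$ is then a unit of $\cO$. So there is a finite set $\cP$ of polynomials over $\cO$, of these degrees and equal to $1$ at $\omega$, such that on each such $T$ some member of $\cP$ vanishes. Let $\kappa\in R\setminus\fp$ be a common denominator for $\cP$.

For $h\in\{0,\dots,q\}^{n+1}$ and $\alpha\in R^q$, define an $R$-valued function of $f=(f_0,\dots,f_n)\in\cP^{n+1}$ by
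\[
g_{h,\alpha}(f)=\kappa^{n+1}\prod_{v=0}^n f_v(\alpha_1,\dots,\alpha_{h_v},\omega_{h_v+1},\dots,\omega_q).
\]
The ring $\cO[R]$ of the multiplicative monoid of $R$ acts by $[x]\br g=\br{xg}$. For $\nu=\sum\nu_x[x]$ and a multiplicative function $\chi$ on $R$, put $\nu(\chi)=\sum\nu_x\chi(x)$. This is multiplicative in $\nu$. Let $\chi_j(x)=x^j$.

\begin{lemma}
\label{lem:null}
There is $\nu\in\cO[R]$ such that $\nu(\chi_1),\dots,\nu(\chi_n)$ are units, and the following holds for all $h,\alpha,a$. If $g(z)$ denotes $g_{h,\alpha}$ with $\alpha_a$ replaced by $z$, then
\begin{equation}
\label{eq:null}
\nu\sum_{z\in\Sigma}c_a(z)\br{g(z)}\equiv\nu\br{g(\omega_a)}\pmod J.
\end{equation}
\end{lemma}

\begin{proof}
Consider the products $\chi(x)=\gamma_1(x)\cdots\gamma_b(x)$, where $1\le b\le n$ and the $\gamma_i$ are Galois automorphisms. Call $\chi$ {\em tame} if it agrees modulo $\fp$ with some $\chi_j$, $1\le j\le n$. If $\chi$ is not tame, independence of characters gives $\mu\in\cO[R]$ with $\mu(\chi)\equiv0$ and all $\mu(\chi_j)\equiv1$ modulo $\fp$. Let $\nu$ be the product of the elements $\mu-\mu(\chi)[1]$ over these $\chi$. Then each $\nu(\chi_j)$ is a unit, and $\nu(\chi)=0$ unless $\chi$ is tame.

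Suppose $\chi$ is tame. Evaluating at an $x\equiv1\pmod\fp$ that lies in all the other primes over $p$, we see that each $\gamma_i$ fixes $\fp$. So $\gamma_i$ is a power of Frobenius, say the $e_i$-th, and $\sum p^{e_i}\equiv j\pmod{p^e-1}$, where $p^e=|R/\fp|>\ell$. Whenever $p$ of the exponents agree modulo $e$, replace them by a single exponent larger by one. After fewer than $n$ such carries, and none if $p>n$, we reach the base $p$ expansion of $j$. We may therefore take $|e_i|\le n$, with $e_i=0$ if $p>n$. In both cases $Qp^{e_i}$ is an integer between $1$ and $n^{2n}$.

We check \eqref{eq:null} by the moment criterion. It suffices to use the products $\prod_i\gamma_i(g(f^{(i)}))$ with $f^{(i)}\in\cP^{n+1}$. The moment of each side has the factor $\nu(\chi)$, so we may assume that $\chi$ is tame. For $\beta\in\{\beta_1,\dots,\beta_\ell,\eta_a\}$, the product at $g=g(\beta^Q)$ is then the value at $\beta$ of a single polynomial, of degree at most $n\cdot n^{2n}(n+1)(k-1)<\ell$. Now apply \eqref{eq:lagrange}.
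\end{proof}

\subsection{Operators}
\label{ss:op}
Divide $[0,q]^{n+1}$ into unit cubes, and consider those cubes $b$, of any dimension, on which some coordinate is identically $q$. Choose such a coordinate $v(b)$. Let $\supp b$ be the set of coordinates not identically zero on $b$. Let $\dir b$ be the set of $a$ such that $[a-1,a]$ is a factor of $b$. A {\em flat} for $b$ is a subset $U\subset\Sigma^q$ obtained by fixing the coordinates $\alpha_a$ with $a\notin\dir b$. It has at most $\ell^n$ points. The pairs $(b,U)$ span a chain complex, with
\[
\partial(b,U)=\sum_{b'}[b:b']\sum_{U'\subset U}\Bigl(\prod_{a\in\dir b\setminus\dir b'}c_a(\alpha_a)\Bigr)(b',U').
\]
Here $U'$ runs over the flats for $b'$, and the $\alpha_a$ are its fixed coordinates. If $c(U)=\prod_{a\notin\dir b}c_a(\alpha_a)$, then $b\mapsto\sum_Uc(U)(b,U)$ is a chain map.

Let $G_{b,U}$ be the $R$-module spanned by the $g_{h,\alpha}$, with $h$ a vertex of $b$ and $\alpha\in U$. Its elements depend only on the $f_v$ with $v\in\supp b$. Moreover,
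\begin{equation}
\label{eq:guard}
f_{v(b)}|_U=0\quad\Longrightarrow\quad g(f)=0\text{ for all }g\in G_{b,U}.
\end{equation}
We construct operators, natural in the simplicial set $W$,
\[
H_{b,U}:\cO[W_j]\to I(G_{b,U}\otimes\Gamma W)_{j+\dim b}\otimes\cO\qquad(j+\dim b\le n),
\]
which satisfy
\begin{equation}
\label{eq:H}
\partial H_{b,U}-(-1)^{\dim b}H_{b,U}\partial=H_{\partial(b,U)}
\end{equation}
and take values in $J$ when $\dim b>0$. For a vertex, set $H_{h,\alpha}(y)=\nu\br{g_{h,\alpha}\otimes y}$. If $b$ is an edge with $\dir b=\{a\}$, the functions at its two ends coincide when $\alpha_a=\omega_a$. So the right side of \eqref{eq:H} has values in $J$, by Lemma~\ref{lem:null} and the moment criterion in $G_{b,U}$. For larger cubes this holds by induction. By \eqref{eq:Q}, we can then solve \eqref{eq:H} in $J$ on the universal $j$-simplex, by induction on $j$, and extend by naturality.

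Let $E$ be a simplicial module over a commutative ring containing $G_{b,U}$, with $E_0=E_1=0$. Taking $W=E$ and composing with the multiplication $G_{b,U}\otimes\Gamma E\to E$, we let $H_{b,U}$ act on $I(E)\otimes\cO$. By naturality it commutes with the maps induced by scalars. Each simplex occurring in $H_{b,U}\br y$ is a $G_{b,U}$-linear combination of iterated faces and degeneracies of $y$.

\subsection{Iteration}
For coloured $K$ we define free $\cO$-complexes $C^0,\dots,C^r$. Their basis elements, called {\em cells}, have a face relation and a carrier in $K$. The complex $C^0$ is the simplicial chain complex. A cell of $C^{i+1}$ is a tuple $(b,U,\be,e)$. Here $\be=(e_v)_{v\in\supp b}$ is a flag of cells of $C^i$ with $\dim e_v=v$, and $e$ is a face, possibly improper, of all the $e_v$. The tuple has dimension $\dim b+\dim e\le n$. Its carrier is that of the largest $e_v$, and its {\em guard} is $e_{v(b)}$. Its faces are obtained by shrinking $b$, $U$ and $e$ and restricting $\be$. Its boundary is that of the tensor product $(b,U)\otimes e$.

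By induction a $j$-cell has at most $(3\ell)^j\le B$ faces. Hence each cell of $C^i$ is the largest member of the flag for at most $N$ cells of $C^{i+1}$.

Define $\sd(e)=(e)\otimes e+e*\sd(\partial e)$ recursively, where $e*$ adds $e$ at the head of a flag. The boundary formula for a cone shows that this is a chain map from $C^i$ to the tensor product of the flag complex with $C^i$. Radial projection identifies the complex of our cubes $b$ with a subdivision of $\Delta$. Replace each flag $\be$ by the cubical chain subdividing the face of $\Delta$ spanned by its dimensions, and then replace each $b$ by $\sum c(U)(b,U)$. We obtain a carried chain map $\sd:C^i\to C^{i+1}$.

Let $\cF_\tau$ be the set of all assignments of a polynomial $f_e\in\cP$ to each cell $e$ of $C^0,\dots,C^{r-1}$ with carrier $\tau$. Define chain maps, with values in $I(R\otimes E(\sigma))\otimes\cO$ on cells with carrier $\sigma$, by
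\[
\psi_0(\sigma)=\br{w\sigma},\qquad \psi_{i+1}(b,U,\be,e)=H_{b,U}\psi_i(e),
\]
where $f_v$ is read as $f_{e_v}$. Modulo $J$, only the term $(e)\otimes e$ contributes to $\psi_{i+1}\sd(e)$. Applying \eqref{eq:null} in each of the $q$ coordinates gives $\psi_{i+1}\sd\equiv\theta\psi_i$, where $\theta=\nu[\kappa^{n+1}]$. Thus $\phi_1=\psi_r\sd^r$ satisfies
\begin{equation}
\label{eq:phi1}
\phi_1(\tau)\equiv\theta^r\br{w\tau}\pmod J.
\end{equation}

Of the $r$ operators composed in $\psi_r(e)$, at most $n$ have positive degree. The others are $\nu$ times a scalar, and they commute with everything. Since $\nu^r$ has at most $(r+1)^C$ terms, $\phi_1(\tau)$ involves at most $Cr^CN^r$ simplices. Its coefficients are {\em moderate}, by which we mean that they are integer polynomials, of degree $O(r)$ and $\ell^1$-norm $e^{O(r)}$, in a fixed finite list of elements of $\cO$.

\begin{lemma}
\label{lem:erase}
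For every set $T_r$ of cells of $C^r$ there are $f\in\cF(K)$ and a subcomplex $M$, with $|M|\le|T_r|/d_0^r$, such that $y(f)\in R\otimes\Gamma M$ whenever $y$ occurs in $\psi_r(e)$ for some $e\in T_r$.
\end{lemma}

\begin{proof}
Given $T_{i+1}$, call a cell of $C^i$ {\em overloaded} if it guards at least $k^q/\ell^n$ members of $T_{i+1}$. Let $T_i$ consist of all faces of the overloaded cells, so that $|T_i|\le|T_{i+1}|/d_0$. To each cell that is not overloaded, assign a polynomial in $\cP$ vanishing on the flats of the members it guards. These flats have fewer than $k^q$ points in all. Assign the other polynomials arbitrarily, and let $M=T_0$.

We verify the conclusion for $T_i$ by ascending induction. It is clear for $T_0$. Let $(b,U,\be,e)\in T_{i+1}$. If its guard is not overloaded, then all its simplices vanish at $f$, by \eqref{eq:guard}. Otherwise $e\in T_i$, and the inductive hypothesis applies.
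\end{proof}

\subsection{Passing to the integers}
We first remove $R$ from the simplices. Let $(\zeta_i)$ be a $\Z$-basis of $R$, with dual basis $(\lambda_i)$. In the group ring of $\operatorname{Hom}(R,\Z)$ over $\cO$, put $\Lambda_j=(\sum\zeta_i\br{\lambda_i})^j$. Elements of this group ring map $I(R)\otimes\cO$ to $I(\Z)\otimes\cO$. Writing $z=\br1\in I(\Z)$, we have $\Lambda_j\br x\equiv x^jz^j\pmod{z^{j+1}}$. Therefore
\[
\Lambda_j\theta^r\br1\equiv\theta(\chi_j)^rz^j\pmod{z^{j+1}}\qquad(1\le j\le n).
\]
The $\theta(\chi_j)$ are units, and the coefficients of $z^{j+1},\dots,z^n$ are moderate. Solving a triangular system gives a combination $\Lambda$ of the $\Lambda_j$, with moderate coefficients, such that $\Lambda\theta^r\br1\equiv z\pmod{z^{n+1}}$. By \eqref{eq:phi1}, the map $\phi_2=\Lambda\phi_1$ takes values in $I(E)\otimes\cO$ and satisfies (a).

By moderateness there is $\delta\in R\setminus\fp$, independent of $r$, such that the coefficients of $\delta^r\phi_2$ lie in $R$ and all their conjugates have size $e^{O(r)}$. Now vary the maximal ideal fixed in \ref{ss:prime}. No maximal ideal contains all the resulting $\delta$. So finitely many of them, $\delta_1,\dots,\delta_c$, generate the unit ideal in the ring of integers $R'$ of a number field containing their rings $R$. Raising a B\'ezout identity to the power $cr$ gives $\sum b_i\delta_i^r=1$, where the conjugates of $b_i\in R'$ have size $e^{O(r)}$.

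Take for $\cF_\tau$ the product of the $c$ parameter sets. Form $\sum b_i\delta_i^r\phi_{2,i}$, and apply to its coefficients a fixed additive map $R'\to\Z$ with $1\mapsto1$. The result is an integral carried chain map $\phi_3$ satisfying (a). Each $\phi_3(\tau)$ has at most $Cr^CN^r$ terms, with coefficients of size $e^{O(r)}$.

\subsection{Reducing the coefficients}
Let a variable $\xi$ act by $\xi\br y=\br{4y}$. It acts on $I^i/I^{i+1}$ as $4^i$, so $P(\xi)=\prod_{i=1}^n(\xi-4^i)$ maps $I$ into $J$. As in \ref{ss:op}, there is a natural integral operator $H$ on degrees less than $n$, with values in $J$, such that $\partial H+H\partial=P(\xi)$.

The nonconstant coefficients of $P$ have total absolute value less than $|P(0)|/2$. Given an integer polynomial, divide each coefficient by $P(0)$, rounding toward zero, and subtract the corresponding multiples of $P$. This raises the degree by at most $n$. The new norm is at most half the old one, plus $|P(0)|(\deg+1)$. By repetition, every integer $a$ is congruent modulo $P$ to a polynomial of norm $O(\log(2+|a|))$.

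Make this replacement in all coefficients of $\phi_3$, obtaining a map $\tilde\phi$ into $\Z[\xi]\otimes I(E)$. Then $\partial\tilde\phi-\tilde\phi\partial=P\mu$ for a carried map $\mu$ with $\partial\mu=-\mu\partial$. The Taylor coefficients of $1/P$ are absolutely summable, so $\|\mu\|\le C\|\tilde\phi\|$. Now let $\xi$ act, and put
\[
\phi=\tilde\phi-H\mu.
\]
Then $\partial\phi-\phi\partial=P\mu-(\partial H+H\partial)\mu=0$, and $\phi\equiv\phi_3$ modulo $J$. Also $\|\phi(\tau)\|\le Cr^CN^r\le d_0^{r(1+\eps)}$ for large $r$. This proves (a) and (b).

Let $E^\flat$ be generated by $0$ and the simplices occurring in $\phi$. For (c), attach a copy of $\Delta$ to $K$ along each $\sigma_i$. At the end we restrict $f$ to $K$ and intersect $M$ with $K$. We may thus assume that $y_i$ occurs in $\phi(\sigma_i)$. Then $y_i$ is obtained from a simplex of one $\psi_r(e)$, in one of the $c$ constructions, by additive maps $R\to\Z$, faces, degeneracies and integer combinations. Apply Lemma~\ref{lem:erase} in each construction and take the union of the subcomplexes. This proves Proposition~\ref{prop:alg}.\qed

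\section{Conclusion of proof}
\label{sec:conclusion}

We derive Proposition~\ref{prop:model} from Proposition~\ref{prop:alg}. Factors $C$ depending only on $n$ are harmless, since $d$ is large and $\eps$ is arbitrary.

\subsection{The target}
Realise the simplicial set $\tau\times E(\tau)$ without collapsing its degenerate simplices, which does not alter the homotopy type. Let $Y_\tau$ be the $(n+1)$-skeleton, subdivided barycentrically twice. This defines a simplicial complex $Y$ over $\Delta$. Each $Y_\tau$ is simply connected, because $E_0=E_1=0$. Let $Y^\flat$ be the subcomplex coming from $\Delta\times E^\flat$. It contains every simplex whose vertices it contains.

Star all simplices outside $Y^\flat$ at their barycentres, in order of decreasing dimension. Define a simplicial map $\rho$ to $Y$ by sending each new barycentre to a vertex of its simplex, chosen in $Y^\flat$ whenever possible. Every new simplex is the join of a simplex of $Y^\flat$ and a simplex disjoint from $Y^\flat$. If the first is nonempty, $\rho$ maps the join into $Y^\flat$. Subdivide the subcomplex disjoint from $Y^\flat$ finely, and extend by joins.

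For any prescribed $\eta\in(0,1)$, we obtain a subdivision $L$ of $Y$ that leaves $Y^\flat$ unchanged, in which {\em each simplex either is mapped by $\rho$ into a simplex of $Y^\flat$, or has an image of diameter less than $\eta$}. The map $\rho$ is homotopic to the identity by a carried homotopy.

\subsection{Strength}
We show that $F_0=(\mathrm{id},w):\Delta\to L$ satisfies the condition defining strength $d/2$ when $\eta$ is small. This condition depends only on the carried homotopy class of the map.

Let $Z\subset L(K)$ be a finite subcomplex. Each of its simplices of the first kind is mapped by $\rho$ into an unsubdivided simplex $(x,y)$ with $y\in E^\flat$. Let $Y_1$ be the union of these closed simplices. Proposition~\ref{prop:alg}(c), applied to their components $y$, gives $f$ and a subcomplex $M_1$ with $|M_1|\le|Z|/d$.

For $2\le m\le n$, the volume of $\rho(Z^{(m)})$ outside $Y_1$ is at most $C\eta^2|Z|$. By Lemma~\ref{lem:FF} there is a subcomplex $M_2\subset K$, with $|M_2|\le C\eta^2|Z|$, such that each $Z^{(m)}$ deforms, in a carried way, into $Y_1\cup Y(M_2)\cup Y(K)^{(m-1)}$. Choose $\eta$ with $C\eta^2\le1/d$, and put $K_Z=M_1\cup M_2$.

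Let $M\supset K_Z$, and let $u$ be an $m$-cocycle of $(K,M)$ with coefficients in $A$. Trivialise $A$ over a simplex $\sigma$. Since $m\ge2$, the cocycle $u$ extends linearly to $(\Gamma\sigma)_m$. The formula
\[
\tilde u(x,y)=u(y(f))
\]
defines a cocycle on the unsubdivided complex $Y(K)$, and $F_0^*\tilde u=u$. It vanishes on $Y(M)$, and also on $Y_1$ by the choice of $f$. By the deformation above, its class vanishes on the pair $(Z^{(m)}\cup L(M),L(M))$, and hence on $(Z\cup L(M),L(M))$. So it comes from $H^m(L(K),Z\cup L(M);A)$, as required.

\subsection{Cost}
Let $\mathrm{AW}$ be the Alexander--Whitney diagonal and $\nabla$ the shuffle map. Put
\[
\Phi(\tau)=(\tau,0)+\nabla(1\otimes\phi)\mathrm{AW}(\tau).
\]
This is a carried chain map supported in $Y^\flat$. As a chain of $L$, each $\Phi(\tau)$ therefore has norm at most $Cd^{1+\eps}$. By Proposition~\ref{prop:alg}(a) and \eqref{eq:Q}, there is a carried chain homotopy from $\br w$ to $\phi$. Together with the Eilenberg--Zilber homotopy, it gives a carried chain homotopy $\Psi$ from $(F_0)_*$ to $\Phi$. This vanishes on $\Delta^{(1)}$, because $E(\tau)=0$ when $\dim\tau\le1$.

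We realise $\Psi$ by a carried homotopy, fixed on $\Delta^{(1)}$, by induction on the faces. Let $\dim\tau=j\ge2$. Extend the homotopy to $\tau\times[0,1]$ by retracting onto the bottom and the sides. The image lies in $L_\tau^{(j)}$. Then push the top across the $(j+1)$-simplices of $\Psi(\tau)$, with their multiplicities, joining them to it by paths in $L_\tau^{(1)}$. The prism now represents $\Psi(\tau)$. The final map $F$ sends each $j$-face $\tau$ into $L_\tau^{(j)}$, and it induces $\Phi$.

Next we make $F$ simplicial, again by induction. On the edges it already is. Let $\dim\tau=j\ge2$. We claim that $F|_\tau$ is homotopic, relative to $\partial\tau$ and within $L_\tau^{(j)}$, to a map of the following form. In some triangulation extending that of $\partial\tau$, at most $Cd^{1+\eps}$ disjoint interior $j$-simplices are mapped affinely onto $j$-simplices, and the rest is mapped into $L_\tau^{(j-1)}$.

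For $j\ge3$, the complex $L_\tau^{(j-1)}$ is simply connected. The relative Hurewicz theorem gives $\pi_j(L_\tau^{(j)},L_\tau^{(j-1)})=C_j(L_\tau)$, and $\|\Phi(\tau)\|$ simplices suffice. For $j=2$, the chain $\Phi(\tau)$ is the sum of the triangle $(\tau,0)$ and of $\|\phi(\tau)\|$ spheres $\pm((x,y)-(x,0))$, where $x$ is the degenerate triangle at the first vertex. Attaching these spheres to the triangle gives a disc of the required form. It differs from $F|_\tau$ by a null-homologous sphere, which is null-homotopic in the simply connected complex $L_\tau^{(2)}$. This proves the claim.

Relative simplicial approximation \cite{Z} in $L_\tau^{(j-1)}$ makes the rest of the map simplicial, without creating full simplices. These homotopies stay in $L_\tau^{(j)}$, so they extend over the larger faces without changing the induced chains.

Finally, replace $L$ by the finite subcomplex $F(\Delta)$. The strength condition passes to it by restricting classes. We have obtained a model of strength $d/2$ and cost at most $Cd^{1+\eps}$. This proves Proposition~\ref{prop:model}, and with it Theorems~\ref{thm:main} and~\ref{thm:abs}.\qed

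\section{The linear rate and the fundamental group}
\label{sec:questions}

The strongest statement one could hope for is the following, which we have neither proved nor disproved.

\begin{question}
Does every closed manifold of dimension at least $3$ have metrics of bounded geometry and volume $O(s)$ in which every union of $s$ unit balls deforms into the $1$-skeleton?
\end{question}

Theorem~\ref{thm:main} falls short of this in two ways. First, it loses the factor $s^\eps$. Second, when $\pi_1(X)$ is not free, it reaches only the $2$-skeleton. For the deformation of $2$-polyhedra into the $1$-skeleton, the proof of Theorem~\ref{thm:abs} gives the threshold $V^{3/(n+1)-\eps}$ in bounded geometry, against $V^{2/n}$ for a rescaled fixed metric.

\begin{remark}
The linear rate is elementary above the middle dimension. Take a self-indexing Morse function and a regular level separating the indices $\le n/2$ from the others, and insert there a cylinder of length $Cs$. A union of $s$ unit balls misses some cross-section. Both sides have the homotopy type of complexes of dimension at most $n/2$, so the union deforms into $X^{(\lfloor n/2\rfloor)}$. This settles the question for $n=3$. The difficulty lies in the degrees $m\le n/2$, where cohomology classes can have nonzero products.
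\end{remark}

\end{document}
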